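\documentclass[letterpaper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\F{\mathbb F}
\newcommand\A{\mathbb A}
\renewcommand\P{\mathbb P}
\renewcommand\H{\mathrm H}
\newcommand\Ga{\Gamma}
\newcommand\e{\varepsilon}
\newcommand\p{\mathfrak p}
\newcommand\Br{\mathrm{Br}}
\newcommand\Pic{\mathrm{Pic}}
\newcommand\Gal{\mathrm{Gal}}
\newcommand\Sel{\mathrm{Sel}}
\newcommand\Sha{\mathrm{Sha}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\disc{\mathrm{disc}}
\newcommand\rad{\mathrm{rad}}
\newcommand\nr{\mathrm{nr}}
\newcommand\one{\mathbf 1}

\title{Zero-cycles on hypersurfaces defined by pairs of forms}
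\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ and $G$ be absolutely irreducible forms of the same squarefree degree
$d\geq5$ in disjoint sets of variables, over a number field with a real place.
Assuming finiteness of Tate--Shafarevich groups of superelliptic Jacobians, we
prove the Hasse principle for zero-cycles of degree $1$ on the smooth locus of
$F=G$. This covers all diagonal hypersurfaces of degree $d$ in at least six
variables. We prove the same for surfaces defined by two binary forms satisfying
explicit generality conditions. The proof controls the Selmer groups of two dual
isogenies in families of cyclic twists of prime order.
\end{abstract}

\section{Introduction}

Let $k$ be a number field, and let $X\subset\P^{m+n+1}_k$ be the hypersurface
\begin{equation}\label{X}
F(x_0,\dots,x_m)=G(y_0,\dots,y_n),
\end{equation}
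where $F$ and $G$ are forms of degree $d$. We write $X^\circ$ for its smooth locus.
The \emph{index} of a variety is the greatest common divisor of the degrees of its
closed points. In all cases considered below, a general line shows that the index
of $X^\circ$ divides $d$. A variety satisfies the \emph{Hasse principle for
zero-cycles of degree $1$} if it has index $1$ over $k$ whenever it has index $1$
over every completion of $k$.

A conjecture going back to Colliot-Th\'el\`ene, Sansuc, Kato and Saito predicts
that the Brauer--Manin obstruction is the only obstruction to this principle on
\emph{any} smooth projective variety, see \cite{CT95} and
\cite[Conj.~15.1.3]{CTS21}. If $X$ is smooth of dimension at least $3$, then
$\Br(X)=\Br(k)$ by \cite[Prop.~A.1]{PV}. For $m=n=1$, Gvirtz-Chen and Skorobogatov
\cite[Thm.~1.1, Prop.~1.3]{GS} showed that the algebraic Brauer group of $X$
consists of constant classes when $F$ and $G$ are sufficiently general. One is thus
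led to expect the Hasse principle for zero-cycles of degree $1$ on $X$, however
large $d$ is. For rational points no such principle is expected once $X$ is of
general type, that is, for $d>m+n+2$, see \cite{SW,PV}.

For curves, the conjecture follows from finiteness of the Tate--Shafarevich group
of the Jacobian \cite{Saito}. Much of what is known in higher dimension concerns
fibrations with rationally connected fibres \cite{HW}. Assuming finiteness of
Tate--Shafarevich groups, Swinnerton-Dyer \cite{SD} proved the Hasse principle for
many diagonal cubic surfaces and for diagonal cubic threefolds over $\Q$. His method
was extended to Kummer varieties in \cite{SSD,HS,Har,Mor}, and some of these results
have now been made unconditional \cite{CS26}. Recently Colliot-Th\'el\`ene, Scavia
and Skorobogatov \cite{CTSS} used the method to prove the conjecture, under the same
assumption, for sufficiently general surfaces $y^2=f_1(x_1)f_2(x_2)$ of general type.
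We know of no earlier result of this kind for hypersurfaces of general type.

We use the following two hypotheses.
\begin{itemize}
\item[(R)] For each odd prime $\ell\mid d$ the degree $[k(\mu_\ell):k]$ is even.
\item[(Sha)] For each prime $\ell\mid d$, each finite extension $K/k$ and each
separable binary form $f$ of degree $d$ over $K$, the Jacobian $J$ of the curve
$z^\ell=f(x_0,x_1)$ has finite $\Sha(J/K)[\ell^\infty]$.
\end{itemize}
Hypothesis (R) holds when $k$ has a real place, for instance when $k=\Q$.
Hypothesis (Sha) is a special case of the Tate--Shafarevich conjecture. Let
$\rad(d)$ be the product of the primes dividing $d$. Our main result requires no
generality of $F$ and $G$.

\begin{theo}\label{main}
Let $d\geq5$, and assume {\rm (R)} and {\rm (Sha)}. Let $F$ and $G$ be absolutely
irreducible forms of degree $d$ over $k$. If $X^\circ$ has index $1$ over every
completion of $k$, then its index over $k$ divides $d/\rad(d)$. In particular, for
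squarefree $d$ the variety $X^\circ$ satisfies the Hasse principle for zero-cycles
of degree $1$.
\end{theo}

The theorem applies to every smooth hypersurface (\ref{X}) with $m,n\geq2$. For
squarefree $d$ it proves the above conjecture for these hypersurfaces, under the
two hypotheses.

\subsubsection*{Diagonal hypersurfaces}

A non-degenerate diagonal form in at least three variables is absolutely
irreducible. Hence Theorem \ref{main} has the following consequence, in which the
number of variables does not depend on the degree.

\begin{cor}\label{diag}
Let $d\geq5$ be squarefree, and assume {\rm (R)} and {\rm (Sha)}. Let $N\geq6$ and
$a_1,\dots,a_N\in k^\times$. If the equation
\[a_1x_1^d+\dots+a_Nx_N^d=0\]
has a non-zero solution in every completion of $k$, then the hypersurface it
defines has a zero-cycle of degree $1$. When $d$ is prime, the equation has a
non-zero solution in an extension of $k$ of degree prime to $d$.
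\end{cor}

\subsubsection*{Surfaces}

Now let $F$ and $G$ be separable binary forms, so that $X$ is one of the surfaces
studied in \cite{GS}. Our generality condition is:
\begin{itemize}
\item[$(\star)$] The Galois group of $FG$ over $k(\mu_d)$ is $S_d\times S_d$.
\end{itemize}
For even $d$ we also need a local condition. Call a prime $w\nmid 2$
\emph{nodal for $(F,G)$} if both forms are integral at $w$, the discriminant of $F$
has valuation $1$, and the reduction of $G$ is separable and has a root over the
residue field.
\begin{itemize}
\item[$(\star\star)$] There are primes $w_1$, nodal for $(F,G)$, and $w_2$, nodal
for $(G,F)$, whose norms are congruent to $-1$ modulo $d$.
\end{itemize}

\begin{theo}\label{surf}
Let $d\geq5$, and assume {\rm (R)} and {\rm (Sha)}. Let $F$ and $G$ be binary forms
of degree $d$ satisfying $(\star)$, and also $(\star\star)$ if $d$ is even. If the
surface $X$ has index $1$ over every completion of $k$, then its index over $k$
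divides $d/\rad(d)$.
\end{theo}

\begin{cor}\label{most}
Let $k=\Q$, let $d\geq5$ be squarefree, and assume {\rm (Sha)}. Order the pairs of
integral binary forms of degree $d$ by the maximum absolute value of their
coefficients. Then $100\%$ of the surfaces $F(x_0,x_1)=G(y_0,y_1)$ satisfy the Hasse
principle for zero-cycles of degree $1$.
\end{cor}

\subsubsection*{Outline of paper}

All these results come from Theorem \ref{twist}, which is unconditional. For a
prime $\ell\mid d$ it produces a simultaneous twist of two curves $z^\ell=f_i$
whose Jacobians have divisible $\Sha[\ell^\infty]$. We state it in \S\ref{red},
where we also explain how it yields zero-cycles.

In \S\ref{sel} we study the Selmer groups of two dual isogenies of such a Jacobian.
For odd $\ell$ we work over a field $k$ with $[k(\mu_\ell):k]=2$. There the real
cyclotomic ring acts self-adjointly for the Cassels--Tate pairing, which rules out
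a non-zero finite cyclic module as $\Sha[\ell^\infty]$. This mechanism appears in
\cite{SD} for $\ell=3$, and in the work of Mazur and Rubin on dihedral extensions
\cite{MR07}.

In \S\ref{var} we prove Theorem \ref{twist}. Twisting at inert primes makes the
dimensions of the two Selmer groups differ by exactly $1$, for both curves at once.
For odd $d$ a parity constraint is removed by a quadratic extension of the ground
field, a device also used in \cite{SD}. Twisting at split primes then shrinks the
groups. Lowering a Selmer rank one prime at a time is a technique from
\cite{MR10,HS}. It was applied to superelliptic Jacobians by Yu \cite{Yu}. For
$\ell=2$, Theorem \ref{twist} is a variant of the main result of \cite{CTSS}, with a
different local hypothesis borrowed from \cite{HS}.

In \S\ref{proofs} we deduce the results stated above. For Theorem \ref{main} we
restrict $F$ and $G$ to suitable lines. Remark \ref{limits} lists the cases that
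remain open.

\section{Reduction to a pair of curves}\label{red}

From now on $d\geq5$, and $\ell$ is a prime dividing $d$. Write $\Ga_k$ for the
absolute Galois group of $k$, and $\e\colon\Ga_k\to\F_\ell^\times$ for the
cyclotomic character. Hypothesis (R) says that $-1\in\e(\Ga_k)$ for all such $\ell$.

For a separable binary form $f$ of degree $d$ and a non-zero scalar $t$, let
$C^t\subset\P(1,1,d/\ell)$ be the smooth curve
\[z^\ell=tf(x_0,x_1),\]
and let $J^t$ be its Jacobian. As $C^t\to\P^1$ has degree $\ell$, the index of $C^t$
is $1$ or $\ell$. We write $C_i^t$ and $J_i^t$ when $f=f_i$.

\begin{theo}\label{twist}
Assume that $-1\in\e(\Ga_k)$. Let $f_1,f_2$ be separable binary forms of degree $d$
over $k$, and let $Y\subset\P^3_k$ be the surface $f_1(x)=f_2(y)$. Suppose that:
\begin{itemize}
\item[\rm(a)] the Galois group of $f_1f_2$ over $k(\mu_\ell)$ is $S_d\times S_d$;
\item[\rm(b)] if $d$ is even, there are primes $w_1$, nodal for $(f_1,f_2)$, and
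$w_2$, nodal for $(f_2,f_1)$, whose norms are congruent to $-1$ modulo $\ell$;
\item[\rm(c)] $Y$ has index prime to $\ell$ over every completion of $k$.
\end{itemize}
Then there exist an extension $K/k$ of degree prime to $\ell$ and $t\in K^\times$
such that, for $i=1,2$, the curve $C_i^t$ has index $1$ over every completion of $K$
and the group $\Sha(J_i^t/K)[\ell^\infty]$ is divisible.
\end{theo}

\begin{cor}\label{cycle}
In Theorem \ref{twist}, suppose that the two groups $\Sha(J_i^t/K)[\ell^\infty]$ are
finite. Then the open subset $f_1(x)\neq0$ of $Y$ has a zero-cycle of degree
$r\cdot d/\ell$ with $\ell\nmid r$.
\end{cor}

\begin{proof}
The two groups are finite and divisible, hence zero. The torsor $\Pic^1$ of $C_i^t$
is locally trivial and its class is killed by $\ell$, so it has a $K$-point. The
obstruction to representing this point by a $K$-rational divisor lies in $\Br(K)$.
It vanishes locally, because $C_i^t$ has index $1$ over each completion, so it is
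zero. Thus each $C_i^t$ has a divisor of degree $1$, which we move away from $z=0$.

The product of these divisors involves a closed point of degree prime to $\ell$.
Its residue field $K'$ has degree $r$ prime to $\ell$ over $k$, and there are
$x,y\in (K')^2$ and $z_1,z_2\in (K')^\times$ with $z_1^\ell=tf_1(x)$ and
$z_2^\ell=tf_2(y)$. In the \'etale algebra $K'[c]/(c^{d/\ell}-z_1/z_2)$ we have
$f_1(x)=f_2(cy)$, and this element is a unit. This gives the required zero-cycle.
\end{proof}

We shall twice enlarge the ground field by means of the following standard lemma.

\begin{lem}\label{ext}
Let $E/k$ be a finite Galois extension and $\Sigma$ a finite set of places. For
$v\in\Sigma$ let $A_v$ be an \'etale $k_v$-algebra of degree $N$. There is a field
extension $K/k$ of degree $N$, linearly disjoint from $E$, with
$K\otimes_kk_v\simeq A_v$ for all $v\in\Sigma$.
\end{lem}

\begin{proof}
Choose a monic polynomial over $k$ that is close to a defining polynomial of $A_v$
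for each $v\in\Sigma$, and is Eisenstein at a prime $u\notin\Sigma$ unramified in
$E$. By Krasner's lemma it defines a field $K$ with the given completions. As $K$ is
totally ramified at $u$, we have $K\cap E=k$.
\end{proof}

\section{Selmer groups of cyclic twists}\label{sel}

In this section we assume that $\e(\Ga_k)=\{\pm1\}$, so $\e$ is trivial if and only
if $\ell=2$. We fix a separable form $f$ of degree $d$ with Galois group $S_d$ over
$k(\mu_\ell)$, and write $\Omega\subset\P^1(\bar k)$ for its set of roots.

Let $e_\alpha$, $\alpha\in\Omega$, be the standard basis of $\F_\ell^\Omega$, and put
$\one=\sum e_\alpha$. Define
\[
M=\Big\{a\in\F_\ell^\Omega:\sum a_\alpha=0\Big\}\Big/\F_\ell\one,\qquad
Z=\Big\{a\in\F_\ell^\Omega:\sum a_\alpha=1\Big\}\Big/\F_\ell\one .
\]
Then $Z$ is a torsor under $M$. We denote by $s$ its class in $\H^1(S_d,M)$, and
also the inflation of this class to $\H^1(k,M)$.

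\begin{lem}\label{module}
{\rm(i)} The $S_d$-module $M$ is simple, $M^{S_d}=0$, and $\H^1(S_d,M)$ has
dimension $1$ with basis $s$.

{\rm(ii)} If a subgroup of $S_d$ has an orbit of size prime to $\ell$, then
$\F_\ell^\Omega\simeq M\oplus\F_\ell^2$ as modules for this subgroup, with trivial
action on $\F_\ell^2$.
\end{lem}

\begin{proof}
(i) For a transposition $\tau=(\alpha\beta)$ we have
$(\tau-1)a=(a_\beta-a_\alpha)(e_\alpha-e_\beta)$. Since $d\geq5$, the vectors
$e_\alpha-e_\beta$ are non-zero in $M$, and disjoint pairs give distinct lines.
Hence $\tau$ fixes $a$ modulo $\one$ if and only if $a_\alpha=a_\beta$. It follows
that $M^{S_d}=0$ and that $Z$ has no fixed point, so $s\neq0$. Moreover, a non-zero
submodule contains some $e_\alpha-e_\beta$, and therefore equals $M$.

Let $c$ be a $1$-cocycle. If $\tau'$ is a transposition disjoint from $\tau$, then
$(\tau'-1)c(\tau)=(\tau-1)c(\tau')$. The two sides lie on distinct lines, so both
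vanish. Thus $c(\tau)$ is represented by a vector that is constant outside
$\{\alpha,\beta\}$, that is, $c(\tau)$ is a multiple of $e_\alpha-e_\beta$. As $S_d$
is generated by $d-1$ transpositions, the cocycles form a space of dimension at most
$d-1$. The coboundaries form a space of dimension $d-2$.

(ii) The vector $\one$ and the characteristic function of the orbit are invariant,
and they span a plane on which the standard scalar product is non-degenerate. The
orthogonal complement of this plane maps isomorphically onto $M$.
\end{proof}

Let $\zeta$ be a primitive $\ell$-th root of unity, and let $\sigma$ be the
automorphism $z\mapsto\zeta z$ of $C^t$. It makes $\Z[\zeta]$ act on $J^t$ over
$k(\mu_\ell)$. Put $\lambda=\sigma-\sigma^{-1}$ for odd $\ell$, and
$\lambda=1-\sigma=2$ for $\ell=2$. In both cases $\lambda$ generates the prime ideal
above $\ell$.

The kernel of $\lambda$ consists of the classes of divisors of degree $0$ supported
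at the ramification points of $C^t\to\P^1$. This identifies it with the
$\Ga_k$-module $M$, for every $t$, see \cite[\S6]{PSch}. The classes of divisors of
degree $1$ supported at these points form the torsor $Z$. Hence the map
$\H^1(k,M)\to\H^1(k,J^t)$ sends $s$ to the class of $\Pic^1$ of $C^t$.

Let $\widetilde J^t$ be the quadratic twist of $J^t$ by $\e$. The Galois group acts
on $\lambda$ through $\e$, so $\lambda$ descends to $k$-isogenies
\[\varphi\colon J^t\to\widetilde J^t,\qquad \psi\colon\widetilde J^t\to J^t,
\qquad\psi\varphi=\lambda^2,\]
with kernels $M$ and $M\otimes\e$. The Rosati involution sends $\sigma$ to
$\sigma^{-1}$, so $\psi$ is dual to $\varphi$ up to sign. In particular,
$M^D:=\Hom(M,\mu_\ell)\simeq M\otimes\e$.

For a place $v$ let
\[L_v(t)=\mathrm{Ker}\,[\H^1(k_v,M)\to\H^1(k_v,J^t)]
\simeq\widetilde J^t(k_v)/\varphi J^t(k_v).\]
This subgroup is defined for any $t\in k_v^\times$, and depends only on the class of
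$t$ modulo $\ell$-th powers. For $t\in k^\times$, let $\Sel(t)\subset\H^1(k,M)$ be
the group cut out by the local conditions $L_v(t)$. Let
$\Sel^D(t)\subset\H^1(k,M^D)$ be the group cut out by their annihilators under local
duality. By Tate duality for abelian varieties \cite[\S I.3]{ADT}, these are the
Selmer groups of $\varphi$ and $\psi$. For $\ell=2$ the Weil pairing identifies them.

Since $M$ and $M^D$ have no Galois invariants, the Greenberg--Wiles formula
\cite[Thm.~8.7.9]{NSW} reads
\begin{equation}\label{GW}
\dim\Sel(t)-\dim\Sel^D(t)=\rho(t):=\sum_v\rho_v(t),
\end{equation}
where $\rho_v(t)=\dim L_v(t)-\dim\H^0(k_v,M)$.

\begin{prop}\label{parity}
Suppose that $C^t$ has index $1$ over every completion of $k$. Then $s\in\Sel(t)$.
Suppose further that $\Sel(t)=\F_\ell s$, and that $\rho(t)=1$ if $\ell$ is odd.
Then $\Sha(J^t)[\ell^\infty]$ is divisible.
\end{prop}

\begin{proof}
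The first claim holds because $\Pic^1$ has local points. Put
$B=\Sha(J^t)[\ell^\infty]$. The Cassels--Tate pairing attached to the principal
polarisation is antisymmetric \cite{Fl}, and it is non-degenerate on $B$ if $B$ is
finite \cite[Thm.~I.6.13]{ADT}.

Let $\ell$ be odd. The discrete valuation ring $\mathcal O=\Z_\ell[\zeta+\zeta^{-1}]$
acts on $B$, because $\sigma+\sigma^{-1}$ is defined over $k$. The element
$\lambda^2=\psi\varphi$ is a uniformiser. By (\ref{GW}) we have $\Sel^D(t)=0$, so
$\psi$ is injective on $\Sha(\widetilde J^t)$. Thus $B[\lambda^2]=B[\varphi]$ has
dimension at most $1$, and $B$ is either divisible or a finite cyclic
$\mathcal O$-module.

In the second case let $x$ be a generator. The Rosati involution fixes
$\sigma+\sigma^{-1}$, so for $a\in\mathcal O$ we have
\[\langle ax,x\rangle=\langle x,ax\rangle=-\langle ax,x\rangle .\]
Hence $x$ is orthogonal to $B$, and $B=0$.

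Let $\ell=2$. Then $\dim B[2]\leq1$, so $B$ is divisible or finite cyclic. In the
second case a generator satisfies $2\langle x,x\rangle=0$, so $|B|\leq2$. Poonen and
Stoll \cite[Thm.~8, Cor.~12]{PSt} proved that $\Sha$ of a Jacobian, modulo its
divisible subgroup, has square order if the curve has a divisor of degree $g-1$ over
every completion, where $g$ is the genus. This applies to $C^t$, so $B=0$.
\end{proof}

We now compute the local conditions. Write $\H^1_\nr$ for the kernel of
$\H^1(k_v,M)\to\H^1(k_v^\nr,M)$.

\begin{lem}\label{local}
Let $v\nmid2\ell$ be a prime at which $f$ is integral and $v(\disc f)\leq1$. Let
$t\in k_v^\times$.

{\rm(i)} If $\ell\mid v(t)$, then $C^t$ has index $1$ over $k_v$, we have
$L_v(t)=\H^1_\nr$, and $\rho_v(t)=0$.

{\rm(ii)} Suppose that $\ell\nmid v(t)$ and that $f$ has a factor of degree prime to
$\ell$ over $k_v$. If $\ell=2$, suppose also that $v(\disc f)=0$. Then $C^t$ has
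index $1$ over $k_v$ and $L_v(t)\cap\H^1_\nr=0$. Moreover,
\[
\rho_v(t)=\begin{cases}0&\text{if }\mu_\ell\subset k_v,\\
2-r_v&\text{otherwise,}\end{cases}
\]
where $r_v$ is the number of irreducible factors of $f$ over $k_v$ whose fields have
odd residue degree.
\end{lem}

\begin{proof}
If $v(\disc f)=1$, then the reduction of $f$ has one double root and its other roots
are simple. In a suitable coordinate, Hensel's lemma writes $f$ as the product of an
Eisenstein quadratic polynomial and a factor whose reduction is separable and does
not vanish at the double root. In this case the inertia group $I$ acts on $\Omega$
through a transposition. If $v(\disc f)=0$, it acts trivially.

(i) We may assume that $t$ is a unit. The equation $z^\ell=tf$ defines a proper model
over $\mathcal O_v$. Its special fibre is geometrically integral, as the reduction of
$f$ has a simple root. The model is smooth away from the possible double root, and it
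is regular there by the Eisenstein property. The special fibre has smooth points over
all large extensions of the residue field. These lift, so $C^t$ has index $1$.

By \cite[\S9.5, Thm.~1]{BLR} the N\'eron model of $J^t$ has connected special fibre.
Therefore $J^t(k_v^\nr)$ is $\ell$-divisible, and
$\H^1(k_v^\nr/k_v,J^t(k_v^\nr))=0$ by \cite[Prop.~I.3.8]{ADT}. We get an exact
sequence
\[0\to M^I\to J^t(k_v^\nr)\xrightarrow{\varphi}\widetilde J^t(k_v^\nr)\to0,\]
whose cohomology gives $L_v(t)=\H^1(k_v^\nr/k_v,M^I)=\H^1_\nr$. This group has the
same dimension as $\H^0(k_v,M)$.

(ii) The factor of degree prime to $\ell$ gives a divisor of that degree supported at
the ramification points, so the index is $1$.

Let $I'$ be the kernel of $I\to\Z_\ell(1)$. Its pro-order is prime to $\ell$. For the
twist $t=1$ consider the $\Z_\ell[\zeta]$-modules
\[D=J^1[\ell^\infty]^I\subset D'=J^1[\ell^\infty]^{I'}.\]
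The module $D$ is divisible by the proof of (i), so it is a direct summand of $D'$.
The image of $I$ in $S_d$ has order prime to $\ell$, so
$D[\lambda]=M^I=M^{I'}=D'[\lambda]$. Hence $D=D'$.

The action of $I$ on $J^t[\ell^\infty]$ is its action on $J^1[\ell^\infty]$ twisted
by a surjective character $I\to\langle\sigma\rangle$, and this character is trivial
on $I'$. It follows that
\begin{equation}\label{tors}
J^t(k_v^\nr)[\ell^\infty]=D[1-\sigma]=M^I .
\end{equation}
Since $\e$ is unramified at $v$, we likewise obtain
$\widetilde J^t(k_v)[\ell^\infty]=\H^0(k_v,M\otimes\e)$.

As $v\nmid\ell$, every element of $L_v(t)$ comes from a point
$Q\in\widetilde J^t(k_v)[\ell^\infty]$. If the class of $Q$ is unramified, then
$Q=\varphi(P)$ with $P\in J^t(k_v^\nr)$. Such a point $P$ has $\ell$-power order, so
$P\in M$ by (\ref{tors}), and $Q=0$. This proves that $L_v(t)\cap\H^1_\nr=0$ and that
\[\rho_v(t)=\dim\H^0(k_v,M\otimes\e)-\dim\H^0(k_v,M).\]

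The right hand side is zero if $\mu_\ell\subset k_v$. Otherwise $\e$ restricts to the
unramified quadratic character of $k_v$. By Lemma \ref{module}(ii), the first term is
then the number of irreducible factors of $f$ of even residue degree. The second term
is the number of all irreducible factors minus $2$.
\end{proof}

\section{Variation of the twist}\label{var}

In this section we prove Theorem \ref{twist}. Objects attached to $f_i$ carry the
subscript $i$. We call $t\in k_v^\times$ \emph{admissible} if both curves $C_i^t$ have
index $1$ over $k_v$. An element of $k^\times$ is admissible if it is admissible at
every place. Let $E$ be the splitting field of $f_1f_2$ over $k(\mu_\ell)$.

\medskip

\noindent\emph{Step} 1: \emph{change of the ground field.}
If $\ell$ is odd, replace $k$ by the subfield of $k(\mu_\ell)$ fixed by $-1$. This
extension has degree prime to $\ell$, and the primes $w_i$ of (b) split completely in
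it. So (a), (b) and (c) are preserved, and now $\e(\Ga_k)=\{\pm1\}$.

Let $S_0$ consist of the archimedean places, the primes dividing $2\ell$, and the
primes at which one of the $f_i$ is not integral or has non-unit discriminant. When
$d$ is even we leave $w_1$ and $w_2$ out of $S_0$.

By (c), for each $v\in S_0$ the surface $Y$ has a point over an extension $k'_v/k_v$
of degree $n_v$ prime to $\ell$. As $Y$ is smooth, we can take this point $(x,y)$ with
$f_1(x)\neq0$. Then $t_v=f_1(x)^{-1}$ is admissible over $k'_v$.

Put $N=\prod n_v$ if $d$ is even, and $N=2\prod n_v$ if $d$ is odd. In both cases $N$
is prime to $\ell$. Lemma \ref{ext} gives an extension $K/k$ of degree $N$, linearly
disjoint from $E$, with $K\otimes k_v\simeq(k'_v)^{N/n_v}$ for $v\in S_0$. When $d$
is even we also require $w_1$ and $w_2$ to split completely in $K$.

Rename $K$ as $k$ and $EK$ as $E$. Let $S$ be the set of places above $S_0$, and
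replace each $w_i$ by a prime above it. We are now in the following situation.
\begin{itemize}
\item[(A)] $\Gal(E/k)=S_d\times S_d\times\e(\Ga_k)$.
\item[(B)] Every place $v\notin S$ is a prime not dividing $2\ell$ at which both $f_i$
are integral and $v(\disc f_i)\leq1$.
\item[(C)] For each $v\in S$ we are given an admissible $t_v\in k_v^\times$. If $d$ is
odd, then $\sum_{v\in S}\rho_{i,v}(t_v)$ is even for $i=1,2$.
\item[(D)] If $d$ is even, the primes $w_1,w_2$ are as in (b) and lie outside $S$.
\end{itemize}
The parity statement in (C) holds because each local term is repeated $N/n_v$ times,
and this number is even when $d$ is odd.

\medskip

\noindent\emph{Step} 2: \emph{twisting at one prime.}
Let $T\supset S$ be a finite set of places, with $w_1,w_2\notin T$ if $\ell=2$.
Suppose that admissible elements $t_v$ are given for $v\in T$. Let $H$ be the maximal
abelian extension of $k$ of exponent $\ell$ unramified outside $T$.

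We have $H\cap E=k$. For odd $\ell$ this is because the group in (A) has no quotient
of order $\ell$. For $\ell=2$ the quadratic subfields of $E$ are generated by the
square roots of $\disc f_1$, of $\disc f_2$ and of their product. Each of them is
ramified at $w_1$ or at $w_2$.

Class field theory identifies $\Gal(H/k)$ with the quotient of the id\`ele group by
$k^\times$, the $\ell$-th powers, and $\prod_{v\notin T}\mathcal O_v^\times$. Let
$h\in\Gal(H/k)$ be the inverse of the image of $(t_v)_{v\in T}$. Take
$g=(g_1,g_2,\pm1)\in\Gal(E/k)$ such that each $g_i$ has a cycle of length prime to
$\ell$. By Chebotarev's theorem there is a prime $\p\notin T$, at which both
discriminants are units, with Frobenius conjugate to $(g,h)$.

The id\`ele with components $t_v$ on $T$, a uniformiser at $\p$, and $1$ elsewhere has
trivial image in $\Gal(H/k)$. So there is $t\in k^\times$ such that
\[
t\in t_vk_v^{\times\ell}\ \ (v\in T),\qquad \ell\nmid v_\p(t),\qquad
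\ell\mid v(t)\ \ (v\notin T\cup\{\p\}).
\]
By Lemma \ref{local}, this $t$ is admissible.

We call an admissible $t$ \emph{good} if $\ell$ is odd, or if $\ell=2$ and $t$ has even
valuation at $w_1$ and $w_2$. The element just constructed is good. Conversely, given a
good $t$, we can apply the construction with $T=S\cup\{v:\ell\nmid v(t)\}$ and $t_v=t$.
We call the resulting good element $t'$ a \emph{modification of $t$ of type $g$}. By
Lemma \ref{local}(i) it satisfies
\begin{equation}\label{modif}
L_{i,v}(t')=L_{i,v}(t)\ \ (v\neq\p),\qquad
\rho_i(t')=\rho_i(t)+\rho_{i,\p}(t').
\end{equation}
By Lemma \ref{local}(ii), the last term is $0$ if $\e(g)=1$. Otherwise it is $2$ minus
the number of cycles of $g_i$ of odd length.

\medskip

\noindent\emph{Step} 3: \emph{there is a good $t$, with $\rho_1(t)=\rho_2(t)=1$ if
$\ell$ is odd.}
For $\ell=2$ apply Step 2 with $T=S$ and $g=1$. Now let $\ell$ be odd.

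Suppose that $d$ is odd. Step 2 with $T=S$ and $g=1$ gives a good $t$, and both
$\rho_i(t)$ are even by (C). A modification of type $(g_1,g_2,-1)$ changes $\rho_i$ by
$+1$ if $g_i$ has cycle type $(1,d-1)$, and by $-1$ if $g_i$ has cycle type
$(1,1,d-2)$. By (A) we may choose $g_1$ and $g_2$ independently. Steps of the form
$(\pm1,\pm1)$ lead from any pair of even integers to $(1,1)$.

Suppose that $d$ is even. At $w_i$ both $1$ and a uniformiser $\pi$ are admissible, by
Lemma \ref{local}. Indeed, over $k_{w_i}$ the form $f_i$ has a quadratic factor and
$f_{3-i}$ has a linear factor. We also have $\mu_\ell\not\subset k_{w_i}$.

The Eisenstein factor of $f_i$ has residue degree $1$, and the other factors are
unramified of total degree $d-2$. Hence $\rho_{i,w_i}(\pi)$ is odd. All factors of
$f_{3-i}$ are unramified, of total degree $d$, so $\rho_{3-i,w_i}(\pi)$ is even. Both
local terms vanish when $\pi$ is replaced by $1$.

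We can therefore choose $t_{w_1}$ and $t_{w_2}$ so that Step 2, with
$T=S\cup\{w_1,w_2\}$ and $g=1$, gives a good $t$ with both $\rho_i(t)$ odd. A
modification of type $(g_1,g_2,-1)$ changes $\rho_i$ by $2$, $0$ or $-2$ when $g_i$ has
cycle type $(2,d-2)$, $(1,d-1)$ or $(1,1,1,d-3)$, respectively. Again we reach $(1,1)$.

\medskip

\noindent\emph{Step} 4: \emph{shrinking the Selmer groups.}
Let $t$ be as in Step 3, and suppose that $\Sel_1(t)\neq\F_\ell s_1$. We shall find a
modification $t'$ such that
\begin{equation}\label{goal}
\Sel_1(t')\subsetneq\Sel_1(t),\qquad\Sel_2(t')=\Sel_2(t),\qquad
\rho_i(t')=\rho_i(t)\ \ (i=1,2).
\end{equation}

Choose $x\in\Sel_1(t)\setminus\F_\ell s_1$. If $\ell$ is odd, then (\ref{GW}) lets us
choose a non-zero $y\in\Sel_1^D(t)$. If $\ell=2$, let $y$ be the image of $x$ under
$\Sel_1(t)\simeq\Sel^D_1(t)$. We represent $x$ and $y$ by cocycles. Let $H$ and $h$ be
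as in Step 2.

We claim that $x$ and $y$ restrict to surjective homomorphisms from $\Ga_{EH}$ to $M_1$
and $M_1^D$. The group $\Gal(EH/k)$ is the product of $S_d$ and a group acting trivially
on $M_1$. By Lemma \ref{module}(i) and inflation-restriction,
\[\H^1(\Gal(EH/k),M_1)=\F_\ell s_1 .\]
So the restriction of $x$ is non-zero. For $\ell=2$ this deals with $y$ as well. For
odd $\ell$ the central element $(1,1,-1)$ of $\Gal(E/k)$ acts on $M_1^D$ as $-1$. Hence
$\H^1(\Gal(EH/k),M_1^D)=0$, and the restriction of $y$ is non-zero. The images of the
restrictions are submodules of simple modules, which proves the claim.

Take $g=(g_1,g_2,1)$, where $g_1$ has cycle type $(1,1,d-2)$ and $g_2$ has cycle type
$(1,d-1)$. By Lemma \ref{module}(ii), the spaces $M_1/(g-1)M_1$ and
$M_1^D/(g-1)M_1^D$ have dimension $1$, while $g-1$ is invertible on $M_2$ and on
$M_2^D$.

Let $\gamma_0\in\Ga_k$ lift $(g,h)$. For $u\in\Ga_{EH}$ we have
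$x(\gamma_0u)=x(\gamma_0)+g\,x(u)$. So the elements $u$ with
$x(\gamma_0u)\in(g-1)M_1$ form a coset of a subgroup of index $\ell$. The same is true
for $y$. For $\ell=2$ these two cosets coincide, and for $\ell\geq3$ they cannot cover
$\Ga_{EH}$. Thus there is a lift $\gamma$ of $(g,h)$ with
\[x(\gamma)\notin(g-1)M_1,\qquad y(\gamma)\notin(g-1)M_1^D .\]

The restrictions of $x$ and $y$ cut out a finite extension of $EH$ which is Galois over
$k$. In Step 2 choose $\p$ with Frobenius conjugate to $\gamma$ in this extension, and
let $t'$ be the resulting modification. Since $\e(g)=1$, we have $\rho_i(t')=\rho_i(t)$.
Local duality and the local Euler characteristic formula give $\H^1(k_\p,M_2)=0$, so
$\Sel_2(t')=\Sel_2(t)$ by (\ref{modif}).

An unramified class at $\p$ is determined by its value at Frobenius modulo $g-1$. Hence
$x_\p$ spans the line $\H^1_\nr(k_\p,M_1)$, and $y_\p$ spans the line
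$\H^1_\nr(k_\p,M_1^D)$. These lines are exact annihilators of each other
\cite[Thm.~I.2.6]{ADT}.

Let $\xi\in\Sel_1(t')$. By (\ref{modif}), the local pairings of $\xi$ and $y$ vanish at
all $v\neq\p$. By global reciprocity the pairing at $\p$ vanishes too, so $\xi_\p$ is
unramified. But $L_{1,\p}(t')\cap\H^1_\nr=0$ by Lemma \ref{local}(ii). So $\xi_\p=0$,
and therefore $\xi\in\Sel_1(t)$. Since $x_\p\neq0$, we have $x\notin\Sel_1(t')$. This
proves (\ref{goal}).

\medskip

\noindent\emph{Step} 5: \emph{conclusion.}
Repeat Step 4 for $f_1$, and then with the roles of $f_1$ and $f_2$ exchanged. The
Selmer groups are finite and always contain $s_i$. So we arrive at an admissible $t$
with $\Sel_i(t)=\F_\ell s_i$ for $i=1,2$, and with $\rho_i(t)=1$ if $\ell$ is odd.
Proposition \ref{parity} finishes the proof of Theorem \ref{twist}. \qed

\section{Proofs of the main results}\label{proofs}

\begin{proof}[Proof of Theorem \ref{surf}]
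For each prime $\ell\mid d$ the hypotheses of Theorem \ref{twist} hold with
$(f_1,f_2)=(F,G)$. By Corollary \ref{cycle}, the $\ell$-adic valuation of the index of
$X$ is smaller than that of $d$. Since the index divides $d$, it divides $d/\rad(d)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{most}]
Condition $(\star)$ fails on a thin set, which has density zero
\cite[Ch.~13]{SerreMW}. Let $d$ be even, and let $p\equiv-1\bmod d$ be a large prime.
Whether $p$ is nodal for $(F,G)$ depends only on the coefficients modulo $p^2$.

The reduction of $F$ has one double root and otherwise simple roots with probability
$p^{-1}+O(p^{-2})$. A proportion $1-p^{-1}$ of the lifts of such a reduction have
discriminant of valuation $1$. The probability that the reduction of $G$ is separable
and has a root is bounded below. So $p$ is nodal with probability at least $c/p$, for
some $c=c(d)>0$.

These events are independent for distinct primes, and the sum of $1/p$ over
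$p\equiv-1\bmod d$ diverges. Hence the pairs without such a prime have density zero.
The same applies to $(G,F)$, so $(\star\star)$ holds with density $1$. Now apply
Theorem \ref{surf}.
\end{proof}

For a form $F$ in $m+1$ variables and vectors $p,q\in\A^{m+1}$ we write
\[F_{p,q}(x_0,x_1)=F(x_0p+x_1q).\]

\begin{lem}\label{lines}
Let $F$ be an absolutely irreducible form of degree $d$ over $k$.

{\rm(i)} For indeterminate $p$ and $q$, the Galois group of $F_{p,q}$ over
$\bar k(p,q)$ is $S_d$.

{\rm(ii)} For all but finitely many primes $v$, each of the following conditions holds
on a non-empty open subset of $k_v^{m+1}\times k_v^{m+1}$:
\begin{itemize}
\item[$(\alpha)$] $F_{p,q}$ is integral, and its reduction is separable and has a root
over the residue field;
\item[$(\beta)$] $F_{p,q}$ is integral and $v(\disc F_{p,q})=1$.
\end{itemize}
\end{lem}

\begin{proof}
By Bertini's theorem a general plane section of $F=0$ is an integral curve of degree
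$d$. In characteristic zero the monodromy group of the line sections of such a curve is
$S_d$, see \cite[Ch.~III, \S1]{ACGH}. This gives (i). Moreover, a general tangent line
to this curve has contact of order $2$ at one point and meets the curve transversally,
at smooth points, elsewhere.

Let $W\subset\A^{m+1}$ be the locus where $F(p)=0$ and $dF(p)\neq0$. It is
geometrically integral. On a dense open subset of $W\times\A^{m+1}$ the form $F_{p,q}$
is separable with root $(1:0)$. On a dense open subset of the vector bundle
$\{(p,q):p\in W,\ dF(p)q=0\}$ it has $(1:0)$ as a double root and its other roots are
simple. By the Lang--Weil estimates, both open sets have points over the residue field
of almost every prime $v$.

Any lift of a point of the first set satisfies $(\alpha)$. For a point of the second
set we can choose the lift of $p$ so that $v(F(p))=1$, because $dF(p)$ is non-zero
modulo $v$. The factor of $F_{p,q}(1,x)$ reducing to $x^2$ is then Eisenstein, which
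gives $(\beta)$ for $v\nmid2$. Both conditions are open.
\end{proof}

We use Hilbert's irreducibility theorem in the following form. Let $k'/k$ be a finite
extension, and let $\Phi\in k'[\mathbf u,\mathbf x]$ be irreducible of positive degree
in $\mathbf x$, where $\mathbf u$ and $\mathbf x$ are tuples of variables. The
$k$-points $\mathbf u_0$ for which $\Phi(\mathbf u_0,\mathbf x)$ is not irreducible over
$k'$ form a thin set. The complement of a thin set is dense in any finite product of
completions. See \cite[Ch.~9]{SerreMW} and \cite[Ch.~3]{SerreG}. Applied to a Galois
resolvent, this allows us to specialise parameters without changing a Galois group.

\begin{proof}[Proof of Theorem \ref{main}]
Fix a prime $\ell\mid d$. It is enough to find a zero-cycle on $X^\circ$ of degree
$r\cdot d/\ell$ with $\ell\nmid r$.

\emph{Step} 1. The variety $X^\circ$ is geometrically integral, so it has points in
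almost all completions. At each remaining place it has a point over an extension of
degree prime to $\ell$. By Lemma \ref{ext} we may replace $k$ by an extension of degree
prime to $\ell$, linearly disjoint from $k(\mu_\ell)$, and assume that
$X^\circ(k_v)\neq\emptyset$ for all $v$. We still have $-1\in\e(\Ga_k)$. Local points
are Zariski dense, so $F$ and $G$ have a common value $c_v\in k_v^\times$ at each place
$v$.

Let $\Sigma$ be a finite set containing the archimedean places, the primes dividing
$2d$, and the exceptional primes of Lemma \ref{lines}(ii) for $F$ and for $G$. Enlarge
it so that $G$ takes a unit value over $k_v$ for each $v\notin\Sigma$. By Chebotarev's
theorem there are distinct primes $w_1,w_2\notin\Sigma$ with norms congruent to $-1$
modulo $\ell$.

\emph{Step} 2. By Lemma \ref{lines} and Hilbert's theorem we can choose
$p,q\in k^{m+1}$ such that $f_1=F_{p,q}$ has the following properties:
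\begin{itemize}
\item its Galois group over $k(\mu_\ell)$ is $S_d$;
\item $F(p)\in c_vk_v^{\times d}$ for $v\in\Sigma$;
\item it satisfies $(\beta)$ at $w_1$ and $(\alpha)$ at $w_2$.
\end{itemize}
Let $E_1$ be the splitting field of $f_1$ over $k(\mu_\ell)$. Let $\Sigma_1$ be the
finite set of primes outside $\Sigma$ at which $f_1$ is not integral or has non-unit
discriminant. Thus $w_1\in\Sigma_1$ and $w_2\notin\Sigma_1$. Put
$\Sigma_2=\Sigma\cup\Sigma_1\cup\{w_2\}$.

\emph{Step} 3. We next choose $p',q'\in k^{n+1}$ such that $f_2=G_{p',q'}$ has the
following properties:
\begin{itemize}
\item its Galois group over $E_1$ is $S_d$;
\item $G(p')\in c_vk_v^{\times d}$ for $v\in\Sigma$;
\item it satisfies $(\alpha)$ at each $v\in\Sigma_1$ and $(\beta)$ at $w_2$;
\item at each $v\notin\Sigma_2$, at least one of $G(p')$ and $G(q')$ is a unit.
\end{itemize}
For $v\in\Sigma_2$ the local conditions hold on a product $U_v\times U'_v$ of non-empty
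open sets. First choose $p'$ in all the $U_v$ so that the Galois group over $E_1(q')$,
with $q'$ indeterminate, is still $S_d$. There are only finitely many
$v\notin\Sigma_2$ at which $G(p')$ is not a unit. Now choose $q'$ in all the $U'_v$,
with $G(q')$ a unit at these primes, so that the Galois group over $E_1$ is $S_d$. Both
choices are possible by Hilbert's theorem.

\emph{Step} 4. The pair $(f_1,f_2)$ satisfies (a) and (b) of Theorem \ref{twist}. We
check (c) for the surface $Y\colon f_1(x)=f_2(y)$.

For $v\in\Sigma$ the ratio $f_1(1,0)/f_2(1,0)$ is a $d$-th power in $k_v$, so
$Y(k_v)\neq\emptyset$. For $v\in\Sigma_1\cup\{w_2\}$ one of the two forms has a root in
$\P^1(k_v)$ by Hensel's lemma, so again $Y(k_v)\neq\emptyset$. For $v\notin\Sigma_2$ the
form $f_2$ takes a unit value $u$. The plane curve $f_1(x_0,x_1)=uz^d$ then has good
reduction, hence index $1$ over $k_v$, and it maps to $Y$.

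Corollary \ref{cycle} now gives a zero-cycle of degree $r\cdot d/\ell$, with
$\ell\nmid r$, on the open subset $f_1\neq0$ of $Y$. The linear embedding
\[(x,y)\mapsto(x_0p+x_1q,\ y_0p'+y_1q')\]
sends this subset to the open subset $F\neq0$ of $X$. By Euler's identity the latter is
contained in $X^\circ$.
\end{proof}

Corollary \ref{diag} follows by taking $F=a_1x_1^d+a_2x_2^d+a_3x_3^d$ and letting $-G$
be the sum of the remaining terms.

\begin{rem}\label{limits}
Hypothesis (Sha) is used only in Corollary \ref{cycle}, for two Jacobians for each prime
$\ell\mid d$. They have dimension $(\ell-1)(d-2)/2\geq2$, so the results on elliptic
curves used in \cite{CS26} do not apply to them.

Three cases are not settled here.
\begin{itemize}
\item If $\ell^2\mid d$, we only prove that the index divides $d/\ell$, since we twist by
$\mu_\ell$ and not by the full $\ell$-part of $\mu_d$.
\item If (R) fails, we lose the self-adjoint ring action on which Proposition
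\ref{parity} rests.
\item When a diagonal form in four or five variables is split as in (\ref{X}), one side
has at most two variables. A diagonal binary form has solvable Galois group, so our
theorems do not cover these hypersurfaces.
\end{itemize}
\end{rem}

\begin{thebibliography}{99}

\bibitem{ACGH} Arbarello, E., Cornalba, M., Griffiths, P.~A., Harris, J.:
Geometry of algebraic curves I. Springer-Verlag, New York (1985)

\bibitem{BLR} Bosch, S., L\"utkebohmert, W., Raynaud, M.:
N\'eron models. Springer-Verlag, Berlin (1990)

\bibitem{CT95} Colliot-Th\'el\`ene, J.-L.: L'arithm\'etique du groupe de Chow des
z\'ero-cycles. J. Th\'eor. Nombres Bordeaux \textbf{7}, 51--73 (1995)

\bibitem{CTSS} Colliot-Th\'el\`ene, J.-L., Scavia, F., Skorobogatov, A.~N.:
Zero-cycles on surfaces dominated by products of hyperelliptic curves.
arXiv:2607.18906

\bibitem{CTS21} Colliot-Th\'el\`ene, J.-L., Skorobogatov, A.~N.:
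The Brauer--Grothendieck group. Springer, Cham (2021)

\bibitem{CS26} Colliot-Th\'el\`ene, J.-L., Skorobogatov, A.~N.:
Hasse principles from BSD for small Selmer corank. arXiv:2612.02859

\bibitem{Fl} Flach, M.: A generalisation of the Cassels--Tate pairing.
J. reine angew. Math. \textbf{412}, 113--127 (1990)

\bibitem{GS} Gvirtz-Chen, D., Skorobogatov, A.~N.:
Surfaces defined by pairs of polynomials. arXiv preprint (2023)

\bibitem{Har} Harpaz, Y.: Second descent and rational points on Kummer varieties.
Proc. London Math. Soc. \textbf{118}, 606--648 (2019)

\bibitem{HS} Harpaz, Y., Skorobogatov, A.~N.: Hasse principle for Kummer varieties.
Algebra Number Theory \textbf{10}, 813--841 (2016)

\bibitem{HW} Harpaz, Y., Wittenberg, O.: On the fibration method for zero-cycles and
rational points. Ann. of Math. \textbf{183}, 229--295 (2016)

\bibitem{MR07} Mazur, B., Rubin, K.: Finding large Selmer rank via an arithmetic theory
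of local constants. Ann. of Math. \textbf{166}, 579--612 (2007)

\bibitem{MR10} Mazur, B., Rubin, K.: Ranks of twists of elliptic curves and Hilbert's
tenth problem. Invent. Math. \textbf{181}, 541--575 (2010)

\bibitem{ADT} Milne, J.~S.: Arithmetic duality theorems. 2nd ed. BookSurge (2006)

\bibitem{Mor} Morgan, A.: Hasse principle for Kummer varieties in the case of generic
2-torsion. arXiv:2309.02374

\bibitem{NSW} Neukirch, J., Schmidt, A., Wingberg, K.: Cohomology of number fields.
2nd ed. Springer-Verlag, Berlin (2008)

\bibitem{PSch} Poonen, B., Schaefer, E.~F.: Explicit descent for Jacobians of cyclic
covers of the projective line. J. reine angew. Math. \textbf{488}, 141--188 (1997)

\bibitem{PSt} Poonen, B., Stoll, M.: The Cassels--Tate pairing on polarized abelian
varieties. Ann. of Math. \textbf{150}, 1109--1149 (1999)

\bibitem{PV} Poonen, B., Voloch, J.~F.: Random Diophantine equations. With appendices by
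J.-L.~Colliot-Th\'el\`ene and N.~M.~Katz. Progr. Math. \textbf{226}, pp. 175--184,
Birkh\"auser, Boston (2004)

\bibitem{Saito} Saito, S.: Some observations on motivic cohomology of arithmetic schemes.
Invent. Math. \textbf{98}, 371--404 (1989)

\bibitem{SW} Sarnak, P., Wang, L.: Some hypersurfaces in $\P^4$ and the Hasse-principle.
C. R. Acad. Sci. Paris S\'er. I \textbf{321}, 319--322 (1995)

\bibitem{SerreMW} Serre, J.-P.: Lectures on the Mordell--Weil theorem. 2nd ed.
Vieweg, Braunschweig (1990)

\bibitem{SerreG} Serre, J.-P.: Topics in Galois theory. 2nd ed.
A K Peters, Wellesley (2008)

\bibitem{SSD} Skorobogatov, A.~N., Swinnerton-Dyer, P.: 2-descent on elliptic curves and
rational points on certain Kummer surfaces. Adv. Math. \textbf{198}, 448--483 (2005)

\bibitem{SD} Swinnerton-Dyer, P.: The solubility of diagonal cubic surfaces.
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{34}, 891--912 (2001)

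\bibitem{Yu} Yu, M.: Selmer ranks of twists of hyperelliptic curves and superelliptic
curves. arXiv:1511.07511

\end{thebibliography}
\end{document}
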